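\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\pf}{\noindent{\sl Proof. }}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\td}{\operatorname{td}}
\newcommand{\Ext}{\operatorname{Ext}}

\title{Classical Hurwitz groups over large fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each family of finite simple classical groups, we determine exactly those dimensions $n$ in which the groups are Hurwitz groups over all sufficiently large fields. In particular, for each $n\ge 39$ all but finitely many simple classical groups of dimension $n$ are Hurwitz groups, whatever their type and characteristic. This fails for $n=38$. We also show that linear, unitary and orthogonal simple groups of dimension $n\ge 68$ over large fields of odd order are doubly Hurwitz Beauville groups.
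\end{abstract}

\section{Introduction}

A {\em Hurwitz group\/} is a non-trivial finite quotient of
\[\Delta=\langle X,Y,Z\mid X^2=Y^3=Z^7=XYZ=1\rangle,\]
or equivalently a group of $84(g-1)$ automorphisms of a compact Riemann surface of genus $g\ge 2$. The central problem about these groups is to decide which finite simple groups occur among them.

For the classical groups, most of what is known concerns very small or very large dimensions $n$. The case $n\le 7$, beginning with Macbeath's work~\cite{Mac} on $L_2(q)$, is summarised in~\cite{PT}. Di Martino, Tamburini and Zalesski~\cite{DTZ}, and then Vincent and Zalesski~\cite{VZ}, found many non-Hurwitz groups with $n<32$. At the other end, Lucchini, Tamburini and Wilson~\cite{LTW} proved that $SL_n(q)$ is always a Hurwitz group if $n\ge 287$, and Vsemirnov~\cite{Vs} added sixty smaller values of $n$. Lucchini and Tamburini~\cite{LT} dealt with $Sp_{2m}(q)$, $\Omega^+_{2m}(q)$ and $SU_{2m}(q)$, and for odd $q$ with $\Omega_{2m+7}(q)$ and $SU_{2m+7}(q)$, when $m\ge 371$.

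The work closest to ours is that of Larsen, Lubotzky and Marion~\cite{LLM1,LLM2}. By deforming complex representations of $\Delta$, they showed that for most Dynkin diagrams $X$ there are integers $p_0$ and $e$ such that the untwisted groups $X(p^{el})$ are Hurwitz groups for all $p>p_0$ and $l\ge 1$. For a set of primes of positive density one can take $e=1$. This leaves open the remaining fields, the small characteristics and the twisted groups. Our main result covers all of these, with conditions on $n$ which are both necessary and sufficient.

\begin{theorem}\label{main}
Fix one of the families in Table~\ref{dims}, and a dimension $n$. The simple groups of dimension $n$ in this family are Hurwitz groups for all sufficiently large $q$ if and only if $n$ is listed in the table.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|}
\hline
Family & Range & Values of $n$\\
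\hline\hline
$L_n(q)$ & $n\ge 2$ & $21,\ 26,\ldots,30$, and $n\ge 32$\\
\hline
$U_n(q)$ & $n\ge 3$ & $21,\ 27,\ 28,\ 29,\ 33,\ldots,37$, and $n\ge 39$\\
\hline
$PSp_n(q)$ & $n\ge 4$ even & $14,\ 20,\ 22$, and $n\ge 26$\\
\hline
$\Omega_n(q)$ & $n\ge 7$, $nq$ odd & $15,\ 19,\ 21$, and $n\ge 25$\\
\hline
$P\Omega^+_n(q)$ & $n\ge 8$ even & $20,\ 22$, and $n\ge 26$\\
\hline
$P\Omega^-_n(q)$ & $n\ge 8$ even & $20,\ 22$, and $n\ge 26$\\
\hline
\end{tabular}
\caption{The dimensions in Theorem~\ref{main}.}
\label{dims}
\end{table}

The lower bound on $q$ is independent of the characteristic. It depends on $n$, and we do not make it explicit. For an unlisted $n$ we exhibit infinitely many non-Hurwitz groups, but do not decide every $q$. Combining the theorem with~\cite{LT,LTW} immediately gives the following.

\begin{corollary}\label{cor39}
For each $n\ge 39$, but not for $n=38$, all but finitely many simple classical groups of dimension $n$ are Hurwitz groups. If the groups $P\Omega_n^-(q)$ and $U_{2m+1}(2^e)$ are set aside, there are only finitely many exceptions in all dimensions $n\ge 39$ together.
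\end{corollary}

Jones and Pierro~\cite{JP} call a group a {\em doubly Hurwitz Beauville group\/} if it has two generating triples of type $(2,3,7)$, no member of the first being conjugate to a power of a member of the second. These are the groups attaining the bound $|G|\le 1764\,\chi(\mathcal S)$ for a Beauville surface $\mathcal S$. They showed that $L_n(q)$ has this property for all $q$ if $n\ge 631$, and never if $n\le 7$. For large odd $q$ we can close most of this gap, and include other families.

\begin{corollary}\label{dhb}
For each $n\ge 68$, the simple linear, unitary and orthogonal groups of dimension $n$ are doubly Hurwitz Beauville groups for all sufficiently large odd $q$.
\end{corollary}

The proof of Theorem~\ref{main} uses a linear analogue of the composition of coset diagrams, due to Higman and Conder~\cite{Con}. We form direct sums of a few basic $\Delta$-modules in characteristic $p$ and deform them into irreducible modules. (Certain orthogonal sums were deformed over $\mathbb C$ in~\cite{LLM2}.) The essential point is to arrange that the sum lies on just one component of its representation variety. That component is then defined over $\mathbb F_q$, and we can count its rational points. Section~\ref{tech} develops this method. Section~\ref{suff} applies it to the listed dimensions, Section~\ref{nec} excludes the others, and Section~\ref{beau} proves Corollary~\ref{dhb}.

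\section{Techniques}\label{tech}

Let $q$ be a power of a prime $p$, let $k=\overline{\mathbb F}_p$, and let $K$ be an algebraically closed field of infinite transcendence degree over $k$. Varieties are defined over $k$, while their points may have coordinates in $K$. For a point $\rho$, let $\td\rho$ be the transcendence degree of $k(\rho)$ over $k$. The map $F$ raises coordinates to the $q$th power, and $J_i$ denotes a unipotent Jordan block of size $i$.

\subsection{Some classical results}

A {\em module\/} of {\em sign\/} $\varepsilon=\pm1$ is a finite-dimensional $K$-space $V$ with a triple $(x,y,z)$ of linear maps satisfying
\[x^2=\varepsilon,\qquad y^3=z^7=xyz=1.\]
The group $\langle x,y,z\rangle$ is perfect. We call its Zariski closure the {\em monodromy group\/} of $V$. For modules of sign $1$, that is, $\Delta$-modules, put
\[h(V)=\dim V-\dim V^x-\dim V^y-\dim V^z.\]
For modules $U$ and $V$ of equal sign, put $\ip UV=h(U^*\otimes V)$. This pairing is symmetric, is additive over direct sums, and depends only on the Jordan forms of the generators. Scott's inequality~\cite{Sc} states that
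\begin{equation}\label{scott}
h(V)\ge-\dim V^\Delta-\dim (V^*)^\Delta .
\end{equation}
Thus $\ip UV\ge 0$ if $U$ and $V$ are irreducible and non-isomorphic. For two such $\Delta$-modules, Weil's calculation~\cite{We} gives
\begin{equation}\label{ext}
\dim\Ext^1_\Delta(U,V)=\ip UV+\sum_{g\in\{X,Y,Z\}}\dim\Ext^1_{\langle g\rangle}(U,V).
\end{equation}
Indeed, a cocycle with values in $U^*\otimes V$ is a triple $(a,b,c)$, killed by the norms of $X,Y,Z$ respectively, with $a+xb+xyc=0$, and these last equations are independent because there are no coinvariants. The term $\ip UV$ accounts for the extensions which split over each generator.

We say that $V$ {\em specialises\/} to $V_0$ if, in suitable bases, the triple of $V_0$ lies in the closure over $k$ of the triple of $V$. Then $V_0$ is a reduction of $V$ with respect to a valuation ring containing $k$, so subquotients of $V$ specialise to subquotients of $V_0$. Under specialisation the generators keep their eigenvalues, their Jordan forms can only degenerate, and spaces of invariants or cocycles can only grow.

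Call $V$ {\em rational\/} if it is defined over an algebraically closed field $K_0$ of finite transcendence degree over $k$, and its twist by $F$ is isomorphic to its twist by some $k$-automorphism of $K_0$. A generic point of an $F$-stable irreducible variety of modules is rational. Whenever we combine modules, including several copies of the same one, we take them to be defined over algebraically independent fields. Direct sums of rational modules are then rational. Two such copies of an irreducible module with infinite monodromy group are non-isomorphic, since its character does not take all its values in $k$.

\subsection{Varieties of triples}

Let $G$ be a simple algebraic group, and let $C_1,C_2,C_3$ be conjugacy classes whose images in $G/Z(G)$ have orders dividing $2,3,7$. Define
\[R=\{(x,y,z)\in C_1\times C_2\times C_3\mid xyz=1\},\qquad d=\sum\dim C_i-2\dim G.\]
A {\em component\/} for $G$ will mean an irreducible component of one of these finitely many varieties. It is stable under conjugation, and has dimension at least $\dim G+d$. We call it {\em full\/} if its generic triple generates a dense subgroup of $G$. A full component has dimension greater than $\dim G$, since otherwise its generic triple would be conjugate to a $k$-point, and would generate a finite group.

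Let $\mathfrak g$ be the Lie algebra of the simply connected cover of $G$. A triple is {\em unobstructed\/} if it fixes no non-zero element of $\mathfrak g^*$. This is an open condition.

\begin{lemma}\label{smooth}
An unobstructed triple lies on a unique component, which has dimension $\dim G+d$.
\end{lemma}

\pf We may lift to the simply connected cover. The differential at the identity of the map
\begin{equation}\label{phi}
G^3\to G,\qquad (a,b,c)\mapsto axa^{-1}\,byb^{-1}\,czc^{-1}
\end{equation}
has image $(1-x)\mathfrak g+x(1-y)\mathfrak g+xy(1-z)\mathfrak g$. Its annihilator consists of the elements of $\mathfrak g^*$ fixed by the triple. Thus this map and the multiplication map $C_1\times C_2\times C_3\to G$ are smooth at the points in question.\qed

We write $SO(V)$ for the identity component of the orthogonal group, also when $p=2$. For the classical groups we have the following descriptions.

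\begin{itemize}
\item If $G=SL(V)$, then $\mathfrak g^*=\mathfrak{gl}(V)/K$. By perfectness its invariants are the module endomorphisms modulo scalars. Here $d=\ip VV+2$.
\item If $G=SO(V)$ with $p$ odd, a triple is unobstructed if and only if it preserves no non-zero alternating form. Here $d$ is $e(V):=h(\Lambda^2V)$.
\item If $G=Sp(V)$, a triple is unobstructed if and only if it preserves no non-zero quadratic form. For $p$ odd, $d$ is $e(V):=h(S^2V)$.
\item If $G=SO(V)$ with $p=2$, then $\mathfrak g^*$ is the Lie algebra $\mathfrak{go}(V)/K$ of the adjoint group. Here $\mathfrak{go}(V)$ consists of those $\phi$ for which $u\mapsto(\phi u,u)$ is a multiple of the quadratic form.
\end{itemize}

Let $p=2$ and $\dim V=n$, and let $x$ be an involution with $x-1$ of rank $s$. If $(u,xu)\ne 0$ for some $u$, as must happen when $s$ is odd, then its class in $Sp(V)$ has dimension $s(n-s+1)$. Otherwise the class is smaller. If $x\in SO(V)$ then $s$ is even, and under the same condition its class in $SO(V)$ has dimension $s(n-s)$. (See~\cite{AS}.) When $V$ is symplectic and $x$ acts freely, meaning that $s=n/2$, we put
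\[e(V)=\dim Sp(V)-n^2/4-\dim C_{Sp(V)}(y)-\dim C_{Sp(V)}(z).\]
Then $d\le e(V)$, with equality if $(u,xu)\ne0$ for some $u$. In every case where $e$ is defined,
\begin{equation}\label{add}
e(A\perp B)=e(A)+e(B)+\ip AB.
\end{equation}

Let $\theta$ denote the inverse transpose map on $SL_n$, or conjugation by a reflection defined over $\mathbb F_p$ on $SO_n$. The groups in Table~\ref{dims} arise from the Frobenius endomorphisms $\sigma=F$ and $\sigma=\theta F$.

\begin{theorem}\label{finite}
Let $G=SL_n$, $Sp_n$ or $SO_n$. If $G$ has a $\sigma$-stable full component, and $q$ is sufficiently large in terms of $n$ alone, then the simple group $S$ associated with $G^\sigma$ is a Hurwitz group.
\end{theorem}

\pf Replace $G$ with its adjoint group, so that $S=(G^\sigma)'$, and let $\mathcal Y$ be the closure of the image of the component. Write $\dim\mathcal Y=\dim G+\delta$, where $\delta\ge1$. The varieties $\mathcal Y$ are defined by boundedly many equations of bounded degree, uniformly in $p$. So by Lang and Weil~\cite{LW},
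\[|\mathcal Y^\sigma|=(1+o(1))\,q^{\dim G+\delta},\]
where all estimates depend only on $n$.

We use two results of Larsen and Pink~\cite[Theorems 0.5, 0.6 and \S4]{LP}. There is a constructible family of proper closed subgroups of $G$, independent of $p$, such that any finite subgroup $\Gamma$ contained in no member of the family satisfies
\[(G^\tau)'\le\Gamma\le G^\tau\quad\hbox{and}\quad|\mathcal Y\cap\Gamma^3|=O(|\Gamma|^{\dim\mathcal Y/\dim G}),\]
where $\tau$ is some Steinberg endomorphism with $(G^\tau)'$ simple. The triples in $\mathcal Y$ lying in members of the family form a constructible set of bounded complexity which omits the generic point. Only $O(q^{\dim G+\delta-1})$ of these are fixed by $\sigma$.

Every other triple in $\mathcal Y^\sigma$ generates a perfect group, and hence a group $\Gamma=(G^\tau)'\le S$. The order of $\Gamma$ is within a bounded factor of $r^{\dim G}$, where $r$ is a power of $\sqrt p$. By the Lang--Steinberg theorem, each $r$ gives boundedly many $G$-classes of such subgroups. If $\Gamma\ne S$ then $|S|\le|S:\Gamma|!$, so $r=o(q)$.

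Now $\Gamma$ acts freely by conjugation on its generating triples, so those in $\mathcal Y$ lie in $O(r^\delta)$ orbits of $G$. Summing over $r$ gives $o(q^\delta)$ orbits, each with $O(q^{\dim G})$ points fixed by $\sigma$. Hence almost all triples in $\mathcal Y^\sigma$ generate $S$.\qed

\subsection{The basic modules}

Two of our basic modules have infinite monodromy groups. They come from the theorems of Malle~\cite{Mal}, and of Tamburini and Vsemirnov~\cite{TV}, that $G_2(q)$ for $q\ge5$ and $PSp_6(q)$ for odd $q\ge5$ are Hurwitz groups.

\begin{lemma}\label{seeds}
The group $G_2$ for any $p$, and the group $PSp_6$ for odd $p$, each have an $F$-stable full component. The centralisers of $x,y,z$ have dimensions $6,4,2$ and $9,7,3$ respectively.
\end{lemma}

\pf Call the group $G$, and let $F_0$ be the $p$th power map. For each large prime $l$, choose a Hurwitz generating triple for the simple group over $\mathbb F_{p^l}$. Counting points shows that for any fixed $N$, this group lies in no hypersurface of degree at most $N$ in $G$ once $l$ is large. In particular, the triple is unobstructed. Its unique component is stable under $F_0^l$, and hence under $F_0$ when $l$ exceeds the number of components.

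Some component occurs for infinitely many $l$. It is full, since otherwise all its triples would generate subgroups lying in hypersurfaces of bounded degree. Thus $d>0$. The stated centraliser dimensions are the least possible for elements of orders $2,3,7$, and they give $d=2$. All the relevant classes have even dimension, so these minima are attained.\qed

Let $M_7$, for odd $p$, be the $7$-dimensional module given by the generic triple for $G_2$. Let $N_6$ be the $6$-dimensional module given by the generic triple for $G_2$ if $p=2$, and for $PSp_6$, lifted to $Sp_6$, if $p$ is odd. We call $M_7$ and $N_6$ the {\em seeds}. The lemma determines the classes of the generators, and hence their Jordan forms (see~\cite{La} for unipotent elements of $G_2$).

Let $T_1,T_2,T_3$ be the $2$-dimensional modules of sign $-1$ in which $x,y,z$ have traces $0,-1,\zeta^i+\zeta^{-i}$, where $\zeta$ is a primitive $7$th root of unity. For $p=7$ there is a single such module $T_1$, with $\zeta=1$. For $p\ne7$ they are distinct and permuted by $F$. By~\cite{Mac}, they either give three distinct quotients $L_2(p)$ of $\Delta$, or are the three twists of the natural module for $SL_2(p^3)$. In both cases $T_1\otimes T_2\otimes T_3$ is irreducible.

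\begin{table}[ht]
\centering
\begin{tabular}{|l|l|c|c|c|l|}
\hline
Module & $p$ & $\alpha$ & $\beta$ & $\gamma$ & Source\\
\hline\hline
$M_1$ & odd & $1$ & $1$ & $1$ & trivial module\\
$M_5$ & $7$ & $1$ & $-1$ & $J_5$ & $L_2(7)$\\
$M_6$ & $\ne2,7$ & $2$ & $0$ & $-1$ & $L_2(7)$\\
$M_7$ & odd & $-1$ & $1$ & $0$ & $G_2$\\
$M_7'$ & $\ge5$ & $-1$ & $-2$ & $0$ & $L_2(8)$\\
$M_8$ & $\ge5$ & $0$ & $-1$ & $1$ & $L_2(8)$\\
\hline
$N_6$ & any & $0$ & $0$ & $-1$ & $Sp_6$ or $G_2$\\
$N_8$ & $\ne7$ & $0$ & $-1$ & $1$ & $T_1\otimes T_2\otimes T_3$\\
$N_{16}$ & $7$ & $0$ & $1$ & $J_7^2J_2$ & $T_1\otimes M_8$\\
\hline
\end{tabular}
\caption{The basic modules.}
\label{basic}
\end{table}

The modules in Table~\ref{basic} are irreducible and rational, with dimensions given by their subscripts. The $M_i$ are orthogonal of sign $1$, and the $N_i$ are symplectic of sign $-1$. The entries $\alpha,\beta,\gamma$ describe $x,y,z$. For a semisimple generator the entry is its Brauer character value. For a generator of order $p$, an entry $t\ge0$ means $t$ blocks $J_1$, and $-1$ means one block $J_{p-1}$, all other blocks being $J_p$. For two modules with integer entries,
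\begin{equation}\label{pair}
42\ip V{V'}=nn'-21\alpha\alpha'-28\beta\beta'-36\gamma\gamma',
\end{equation}
provided the two entries for any generator of order $p$ have non-negative product. Directly from the Jordan forms we also have
\begin{equation}\label{pair78}
\ip{M_7}V=\dim V^x-\dim V^y,\qquad\ip{M_8}V=\dim V^y-\dim V^z.
\end{equation}

\subsection{Recognising the classical groups}

Call a module {\em seeded\/} if it specialises to a module in which one composition factor is a seed and all the others have finite monodromy groups. A direct sum with a seeded summand is seeded, since the other summands can be specialised to $k$-points. So is any module specialising to a seeded one.

We need the following consequence of a theorem of Guralnick and Saxl~\cite[Theorem 7.1 and \S8]{GS}: if $n>10$, a connected simple irreducible subgroup of $SL_n$ containing an element $g\ne1$ with $g-1$ of rank at most $2$ is $SL_n$, $Sp_n$ or $SO_n$.

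\begin{lemma}\label{recog}
If $V$ is irreducible and seeded, of dimension $n>10$, then its monodromy group $H$ is $SL(V)$, $Sp(V)$ or $SO(V)$.
\end{lemma}

\pf Let $V_0$ be the given specialisation, $U$ its seed, and $L$ the monodromy group of $U$. The words in the generators which map into $H^\circ$ form a normal subgroup $N$ of finite index in the free group. By Clifford's theorem, $V|_N$ is a sum of conjugate irreducible modules. Now $U|_N$ is irreducible and invariant under conjugation, so by the Brauer--Nesbitt theorem it occurs in the reduction of each of them. It occurs only once in $V_0|_N$, so $H^\circ$ is irreducible. Thus $H^\circ$ is semisimple, of finite index in its normaliser in $SL(V)$, and after conjugation $H$ is defined over $k$.

By Martin's theorem~\cite[Theorem 1.1]{Mar}, the map $H^3/\!/H\to GL(V)^3/\!/GL(V)$ is finite, and so has closed image. Hence some triple in $H$ has the same composition factors as $V_0$. Let $L_1$ be the identity component of its monodromy group. This induces $L$ on $U$, and acts trivially on the other factors.

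In particular, a maximal torus of $L_1$ has just six non-zero weights on $V$, counted with multiplicity. If $H^\circ$ preserved a tensor decomposition $A\otimes B$ with both dimensions at least $2$, then one factor, say $A$, would have at least six distinct weights. Each weight of $B$ would then give at least five non-zero weights of $V$, which is impossible. So $H^\circ$ is simple.

If $L=Sp_6$, then $L_1$ contains a semisimple element with just two eigenvalues different from $1$. If $L=G_2$, take a one-dimensional torus in $L_1$ whose image centralises a long root subgroup $SL_2$. Its non-zero weight spaces on $V$ have dimensions $2,2,1,1$. The last term of the derived series of its centraliser in $L_1$ induces $SL_2$ on each of the first two, and acts trivially on all other weight spaces. It therefore contains a unipotent element $g\ne1$ with $g-1$ of rank at most $2$.

Thus $H^\circ$ is one of the three stated groups. Finally $H/H^\circ$ is both perfect and abelian, so $H=H^\circ$.\qed

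\subsection{Composing modules}

\begin{lemma}\label{compose}
Let $U_1,\ldots,U_m$ be pairwise non-isomorphic irreducible modules of the same sign, all orthogonal or all symplectic. If $p=2$, suppose that they are symplectic of dimensions $\equiv2$ {\rm mod}~$(4)$, with $x$ acting freely. Let $V=U_1\perp\cdots\perp U_m$, and let $G=SO(V)$ or $Sp(V)$ accordingly.
\begin{enumerate}
\item The triple of $V$ is unobstructed, and so lies on a unique component $\mathcal Y$.
\item If the graph joining $i$ to $j$ whenever $\ip{U_i}{U_j}>0$ is connected, then the generic module of $\mathcal Y$ is irreducible.
\item Let $V$ be rational. If $G=Sp(V)$ then $\mathcal Y$ is $F$-stable. If $G=SO(V)$ and some $\dim U_i$ is odd, then $\mathcal Y$ is stable under $F$ and $\theta$.
\end{enumerate}
\end{lemma}

\pf (1) For odd $p$ this is Schur's Lemma. For $p=2$, a non-zero invariant quadratic form on $U_i$ would place its perfect monodromy group in $SO(U_i)$. This is impossible, since $x-1$ has odd rank on $U_i$. In all cases $\dim\mathcal Y=\dim G+e(V)$.

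(2) A proper non-zero submodule $A$ of the generic module specialises to a sum of some of the $U_i$, so it is non-degenerate. Then $B=A^\perp$ specialises to the sum of the others. Both are unobstructed. Their Jordan forms do not change under specialisation, since those of $A\perp B$ do not. Counting the choices for the decomposition and for the two triples, we obtain
\[\dim\mathcal Y\le\dim G+e(A)+e(B).\]
By (\ref{add}) we have $\ip AB\le0$, contradicting connectedness.

(3) The form on each $U_i$ is unique up to scalars. So $F$ sends the triple of $V$ to a conjugate, under the isometry group, of its image under a $k$-automorphism. Such automorphisms preserve $\mathcal Y$. In the orthogonal case, $-1$ on an odd-dimensional $U_i$ centralises the triple and lies outside $SO(V)$. The assertions now follow from uniqueness.\qed

When (2) and (3) apply, we call the generic module of $\mathcal Y$ the {\em composite\/} $U_1+\cdots+U_m$. It is irreducible and rational, and has the same Jordan forms as $V$. If some $U_i$ is seeded and $\dim V>10$, then $\mathcal Y$ is full by Lemma~\ref{recog}.

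To pass to linear and unitary groups, put $f(V)=\ip VV+2-e(V)$. By (\ref{add}),
\begin{equation}\label{fsum}
f(U_1+\cdots+U_m)=\sum_if(U_i)+\sum_{i<j}\ip{U_i}{U_j}-2(m-1).
\end{equation}
For an irreducible orthogonal module with $p$ odd, (\ref{scott}) gives $f(V)=h(S^2V)+2\ge0$.

\begin{lemma}\label{ascend}
Let $V$ be irreducible, rational and seeded, of dimension $n>10$. Suppose that it is orthogonal if $p$ is odd, and a symplectic composite if $p=2$. If $f(V)>0$, then $SL_n$ has a full component stable under $F$ and $\theta$.
\end{lemma}

\pf The unique component $\mathcal Y$ for $SL_n$ containing $V$ is stable under $F$ and $\theta$, since $V$ is rational and self-dual. Suppose that its generic module has a non-zero invariant bilinear form. By specialisation this form is of the same kind as that on $V$, and the generic triple is unobstructed in its isometry group. Then $\dim\mathcal Y\le n^2-1+e(V)$, contradicting $f(V)>0$. Now apply Lemma~\ref{recog}.\qed

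We will also deform modules which are not orthogonal sums. Here we use a parameter count of a kind familiar from the theory of quivers (see~\cite{CB}). If a $\Delta$-module with triple $\eta$ has dimension $n$ and pairwise non-isomorphic composition factors $V_1,\ldots,V_l$, in ascending order, then
\begin{equation}\label{count}
\td\eta\le n^2+l+\sum_i\ip{V_i}{V_i}+\sum_{i<j}\dim\Ext^1_\Delta(V_j,V_i).
\end{equation}
To see this, let $n_i=\dim V_i$. The flag depends on $\sum_{i<j}n_in_j$ parameters. By Lemma~\ref{smooth}, the $i$th diagonal block depends on at most $n_i^2+1+\ip{V_i}{V_i}$. Once the blocks nearer the diagonal are chosen, the $(i,j)$ block lies in a coset of a space of cocycles, of dimension $n_in_j+\dim\Ext^1_\Delta(V_j,V_i)$.

\begin{lemma}\label{direct}
Let $p=2$, let $U$ be irreducible with $x$ acting freely, and let $U'\not\cong U$ be $N_8$ or the trivial module. If $m=\ip U{U'}\ge2$, then $U\oplus U'$ lies on a unique component for $SL(U\oplus U')$, and its generic module is irreducible.
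\end{lemma}

\pf Let $\rho$ be the triple, and $n$ the dimension. Every component through $\rho$ has dimension at least
\[D=n^2+1+\ip UU+\ip{U'}{U'}+2m.\]
Let $\eta$ be a reducible triple specialising to $\rho$. It has two composition factors, with the Jordan forms of $U$ and $U'$. By (\ref{ext}) and (\ref{count}) we have $\td\eta\le D-m+1<D$, so $\eta$ is not generic on a component. If $\eta$ is obstructed, then it has a non-scalar endomorphism and so is a direct sum. The extension parameters then disappear, giving $\td\eta\le D-2m+1\le D-3$.

At $\rho$, the differential of the multiplication map has corank $1$. Locally, $R$ is therefore defined by one equation in a smooth variety of dimension $D+1$. Two components through $\rho$ would meet there in dimension at least $D-1$. Their common points are obstructed by Lemma~\ref{smooth}, a contradiction.\qed

Let $W$ and $W^*$ be the $3$-dimensional irreducible modules for $L_2(7)$, where $p\ne7$. The eigenvalues of $z$ on $W$ are $\zeta,\zeta^2,\zeta^4$. Say that a module has {\em shape\/} $(a,b)$ if it has the Jordan forms of $a$ copies of $N_6$ and $b$ copies of $N_8$.

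\begin{lemma}\label{three}
\begin{enumerate}
\item If $p\ne2,7$, there is an irreducible rational orthogonal module $M_{12}$ of dimension $12$, with $(\alpha,\beta,\gamma)=(0,0,-2)$ and infinite monodromy group.
\item Let $p=2$, and let $V$ be irreducible, rational and seeded, of shape $(a,b)$ with $a,b\ge1$. Then $SL_n$ has an $F$-stable full component for $n=\dim V+4$.
\end{enumerate}
\end{lemma}

\pf In each case we construct a module $E$ with three composition factors $U_i$. Put $m_{ij}=\dim\Ext^1_\Delta(U_i,U_j)$, which is given by (\ref{ext}).

In (1) the factors are $M_6,W,W^*$, and $m_{ij}=\ip{U_i}{U_j}=1$ for $i\ne j$. Let $E$ be the unique module with socle $M_6$ and quotient $W\oplus W^*$.

In (2) the factors are $V,W,K$. We find $m_{12}=\ip VW=b$ and $m_{13}=\ip VK=a$, while $m_{23}=1$ and $\ip WK=0$. The non-split extension $T$ with submodule $W$ and quotient $K$ is therefore non-split over $\langle x\rangle$. So $x$ acts freely on it, and $\ip TT=\ip WW=\ip KK=-2$. Since $\ip TV=a+b>0$, the calculation giving (\ref{ext}) shows that there are non-split extensions with submodule $V$ and quotient $T$. Let $E$ be a generic one.

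In both cases $E$ is rational and has only scalar endomorphisms, and
\[\ip EE=s+2(m_{12}+m_{13}+m_{23}),\quad\hbox{where }s=\sum\ip{U_i}{U_i}.\]
So $E$ lies on a unique component $\mathcal Y$ for $SL_n$, which is $F$-stable of dimension $n^2+1+\ip EE$. Suppose that its generic module is reducible.

If it has three factors, they have the Jordan forms of the $U_i$. The bound (\ref{count}) then falls short of $\dim\mathcal Y$ by at least $m_{12}+m_{13}+m_{23}-2>0$.

Otherwise it has a factor $A$ specialising to a module with factors $U_i,U_j$, and another specialising to $U_l$. The Jordan forms of $A$ are those of $U_i\oplus U_j$, or possibly those of $T$ in case (2). Hence
\[\ip AA\le\ip{U_i}{U_i}+\ip{U_j}{U_j}+2m_{ij}.\]
The extensions between the two factors form a space of dimension at most $m_{il}+m_{jl}$, so (\ref{count}) falls short by at least $m_{il}+m_{jl}-1>0$.

The generic module is therefore irreducible. In (1) its symmetric square has $h=78-42-26-12=-2$, so it is orthogonal by (\ref{scott}). Since $d=2$, it is not conjugate to a $k$-point, so its monodromy group is infinite. In (2) it is seeded, and the eigenvalues of $z$ show that it is not self-dual, so Lemma~\ref{recog} applies.\qed

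\subsection{Enlarging a unipotent class}

In characteristics $3$ and $7$ we need one more operation.

\begin{lemma}\label{jump}
Let $\sigma$ be a Frobenius endomorphism of $G=SL_n$, $Sp_n$ or $SO_n$, with $p$ odd, and let $\rho$ be an unobstructed triple in $G^\sigma$, lying on a component $\mathcal Y_0$. Suppose that one of its members is $g_1g_2$, where $g_1^p=1$ and $g_2\in P^\sigma$ for a $\sigma$-stable connected unipotent subgroup $P$ of exponent $p$ commuting with $g_1$. Then there is a $\sigma$-stable component, with $\mathcal Y_0$ in its closure, on which this member is conjugate to $g_1u$ for generic $u\in P$.
\end{lemma}

\pf Extend (\ref{phi}) to a map $G^3\times P\to G$ by replacing $g_2$ with a variable $u\in P$. At $(1,1,1,g_2)$ the differential is already surjective in the first three variables. So the fibre over $1$ is smooth over $P$ at this point. Its unique irreducible component through the point is $\sigma$-stable and dominates $P$, and the part of it with $u=g_2$ dominates $\mathcal Y_0$. Its generic point gives a triple specialising to $\rho$. This triple is unobstructed, and the unique component containing it has the required properties.\qed

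\begin{corollary}\label{extra}
For large $q$ there are $F$-stable full components with the following seeded generic modules:
\begin{enumerate}
\item $M_{15}$ for $SO_{15}$ when $p=3$, with $(\alpha,\beta,\gamma)=(-1,0,1)$;
\item $M_{21}$ for $SO_{21}$ when $p=7$, with $(\alpha,\beta,\gamma)=(1,0,0)$;
\item $M_{17}$ for $SO_{17}$ when $p=7$, with $(\alpha,\beta)=(1,-1)$ and $z$ of form $J_7^2J_3$;
\item $N_{14}$ for $Sp_{14}$ when $p=7$, of sign $-1$, with $(\alpha,\beta,\gamma)=(0,-1,0)$.
\end{enumerate}
\end{corollary}

\pf For $p=7$, (\ref{pair78}) gives $\ip{M_7}{M_5}=\ip{M_7}{M_8}=2$, so we can define $M_{12}=M_5+M_7$ and $M_{20}=M_5+M_7+M_8$. Start respectively with
\[M_7\perp M_7\perp M_1,\quad M_{20}\perp M_1,\quad M_{12}\perp M_5,\quad N_6\perp N_6\perp T_1.\]
By~\cite{LW}, the summands can be specialised to pairwise non-isomorphic absolutely irreducible modules over $\mathbb F_q$, with the same Jordan forms. This gives an unobstructed triple, and we choose $P$ as follows.

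In (1), the three blocks $J_1$ of $y$ span an orthogonal summand over $\mathbb F_q$. Take $P$ to be maximal unipotent in the corresponding group $SO_3$. In (2), the blocks $J_5J_1^2$ of $z$ similarly give an element of $SO_7(q)$. Take an $F$-stable maximal unipotent subgroup containing it.

In (3), scale the form on $M_5$ so that the two blocks $J_5$ span a split $10$-space. They give a non-regular unipotent element of $SO_{10}^+(q)$. In an $F$-stable Borel subgroup containing it, one of its simple root coordinates is zero. Let $P$ be the subgroup of the unipotent radical on which this coordinate vanishes. Its generic element is subregular, of form $J_7J_3$.

In (4), scale one of the forms so that the two blocks $J_6$ act on a $12$-space $A\oplus A^*$, with $A$ and $A^*$ invariant and totally isotropic. Give a Jordan basis of $A$ the degrees $-2,\ldots,3$, its dual basis the opposite degrees, and a Jordan basis of $T_1$ the degrees $\pm3$, so that $z-1$ raises degrees. Each degree $-3,\ldots,3$ occurs twice. Let $P$ consist of all $u\in Sp_{14}$ such that $u-1$ raises degrees. Its generic element has form $J_7^2$.

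Now apply Lemma~\ref{jump}. If the new generic module were reducible, then as in Lemma~\ref{compose} it would have a proper direct summand whose dimension is that of a sum of some of the original summands. The new Jordan forms $J_3^5$, $J_7^3$, $J_7^2J_3$ and $J_7^2$ rule this out. Lemma~\ref{recog} completes the proof.\qed

\section{Proof of Theorem~\ref{main}: the listed values of $n$}\label{suff}

By Theorem~\ref{finite}, it is sufficient to find a full component stable under $F$, or under $\theta F$ for the twisted groups. We will often use the following cases of (\ref{pair}), valid for $p\ne7$:
\begin{equation}\label{68}
\ip{N_6}{N_6}=\ip{N_8}{N_8}=0,\qquad\ip{N_6}{N_8}=2.
\end{equation}

\subsection{The groups $PSp_n(q)$}\label{sp}

The listed dimensions are those obtained from $14$, $22$ and $30$ by adding multiples of $6$. We first construct seeded modules $N_{14}$, $N_{22}$ and $N_{30}$.

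If $p\ne2,7$, take the composites $N_{14}=N_6+N_8$, $N_{22}=N_{14}+N_8$ and $N_{30}=N_{22}+N_8$. Each pairing involved is $2$.

If $p=2$, take the same three steps using Lemma~\ref{direct} instead. By uniqueness the components are $F$-stable, so we obtain irreducible rational modules of shapes $(1,b)$ for $b=1,2,3$. Their exterior squares have
\[h=91-49-31-13,\quad 231-121-79-33,\quad 435-225-149-63,\]
equal to $-2$ in each case. They are therefore symplectic by (\ref{scott}), and they satisfy the hypotheses of Lemma~\ref{compose}.

If $p=7$, take $N_{14}$ from Corollary~\ref{extra}. Here $\ip{N_6}V$ is the number of blocks $J_7$ of $z$ on $V$, and $\ip{N_{16}}{N_{14}}=224-112-74-32=6$. So we can put $N_{22}=N_{16}+N_6$ and $N_{30}=N_{16}+N_{14}$.

In every characteristic these three modules pair positively with $N_6$. Composing one of them with any number of copies of $N_6$, possibly none, gives the required full components.

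\subsection{The groups $P\Omega_n^\pm(q)$, $q$ even}

Let $U$ be the orthogonal sum of $T_1,T_2,T_3$ and a non-empty collection of copies of $N_6$, $N_{14}$ and $N_{22}$. Each listed $n$ has the form $\dim U+2$. The module $U$ is rational and seeded. It has no non-zero invariant quadratic form, and $h(U)\ge4$ since each summand has $h=1$.

Let $G=SO(V)$ with $\dim V=n$, and let $v$ be a non-singular vector defined over $\mathbb F_p$. Its stabiliser $G_v$ maps bijectively onto $Sp(v^\perp/\langle v\rangle)$. So the triple of $U$ lifts to a triple $\rho$ in $G_v$.

We claim that $\rho$ is unobstructed. A fixed vector outside $v^\perp$, or a non-trivial irreducible submodule of $V$, would give an invariant quadratic form on a summand of $U$. Thus $V$ has socle $\langle v\rangle$, and dually it has a unique maximal submodule $v^\perp$. A non-zero endomorphism killing $v$ has an image with trivial head, trivial socle and only one trivial composition factor, so this image is $\langle v\rangle$. The endomorphisms are therefore spanned by $1$ and $u\mapsto(u,v)v$. The latter is not in $\mathfrak{go}(V)$, which proves the claim.

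The unique component $\mathcal Y$ through $\rho$ is $F$-stable. It is also stable under the reflection in $v$, which centralises $\rho$. To estimate its dimension, put $\dim U=2s$, so that $\dim G-\dim G_v=2s+1$. On $V$ the rank of $x-1$ is $s$ or $s+1$, so its class in $G$ has dimension at least $s(s+2)$, compared with $s(s+1)$ in $G_v$. For $g=y$ or $z$, the corresponding difference is $2s-\dim U^g$. Hence
\[d\ge e(U)+h(U)-2>e(U).\]

Suppose that the generic module has a proper non-zero submodule $A$. This specialises to the preimage in $v^\perp$ of a sum of summands of $U$. So $A$ has odd dimension, and $A\cap A^\perp$ is a non-singular line. The generic triple is then conjugate into $G_v$, and its image in the symplectic group specialises to $U$. This image is unobstructed, so $\dim\mathcal Y\le\dim G+e(U)$, a contradiction. Thus $\mathcal Y$ is full by Lemma~\ref{recog}, and both signs are covered.

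\subsection{The groups $L_n(q)$ and $U_n(q)$, $q$ even}

Consider composites $V$ of $N_6$, $N_{14}$, $N_{22}$ and $N_{30}$. If $V$ has shape $(a,b)$, then (\ref{add}), (\ref{68}) and $e(N_6)=e(N_8)=2$ give
\[h(V)=a,\qquad\ip VV=4ab,\qquad f(V)=2(a-1)(b-1).\]

For even $n$, apply Lemma~\ref{ascend} to $N_{22}+N_6$, $N_{30}+N_6$ and $N_{30}+N_{14}$, with any number of further copies of $N_6$. This covers $n=28,34,36$ and all even $n\ge40$, for both families.

For odd $n$, let $V$ be a composite of $N_{14}$, $N_{22}$ or $N_{30}$ with at least one copy of $N_6$. Then $\ip VK=a\ge2$, so Lemma~\ref{direct} applies to $V\oplus K$. The resulting component is stable under $F$ and $\theta$ by uniqueness. It is full by Lemma~\ref{recog}, since $n$ is odd and $p=2$. This covers $n=21,27,29$ and all odd $n\ge33$.

The only listed groups remaining are $L_n(q)$ for $n=26,30,32,38$. These are given by Lemma~\ref{three}(2), using the modules of dimensions $22,26,28,34$ from \S\ref{sp}.

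\subsection{Orthogonal, linear and unitary groups, $q$ odd}\label{odd}

For $p\ge5$ put $M_{15}=M_7+M_8$. Thus for every odd $p$ we have a seeded module $M_{15}$ with $(\alpha,\beta,\gamma)=(-1,0,1)$. We use the composites in Table~\ref{sums}, where each $M_i$ is denoted by its subscript.

\begin{table}[ht]
\centering
\begin{tabular}{|c|l|l|}
\hline
$n$ & $p\ne2,7$ & $p=7$\\
\hline\hline
$15$ & $15$ & $15$\\
$19$ & $12+7$ & $5+7+7$\\
$20$ & $6+7+7$ & $8+5+7$\\
$22$ & $15+7$ & $15+7$\\
$25$ & $12+6+7$ & $17+8$\\
$31$ & $12+12+7$ & $17+7+7$\\
\hline
$21$ & $15+6$ & $21$\\
$26$ & $12+7+7'$ \ ($p\ne3$) & $7'+5+7+7$\\
$27$ & $15+12$ & $8+5+7+7$\\
$28$ & $15+6+7$ & $21+7$\\
$29$ & $15+7+7'$ \ ($p\ne3$) & $8+7'+7+7$\\
$30$ & $15+15$ & $15+15$\\
$32$ & $12+6+7+7$ & $17+8+7$\\
$33$ & $15+12+6$ & $7'+5+7+7+7$\\
$34$ & $15+12+7$ & $8+5+7+7+7$\\
$35$ & $15+6+7+7$ & $21+7+7$\\
$36$ & $15+15+6$ & $8+7'+7+7+7$\\
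$37$ & $15+15+7$ & $15+15+7$\\
$38$ & $12+12+7+7$ & $17+7+7+7$\\
\hline
\end{tabular}
\caption{Orthogonal composites.}
\label{sums}
\end{table}

By (\ref{pair78}), $M_7$ has pairing $2$ with each of $M_5,M_6,M_7',M_8,M_{12},M_{15}$, and pairing $4$ with $M_{17}$ and $M_{21}$. We also have $\ip{M_{17}}{M_8}=2$ and $\ip{M_{15}}{M_{15}}=4$. For $p\ne7$, (\ref{pair}) gives
\[\ip{M_{15}}{M_6}=4,\quad\ip{M_{15}}{M_{12}}=6,\quad\ip{M_7'}{M_{12}}=\ip{M_7'}{M_{15}}=2.\]
Thus each sum has a connected graph. Each has a seeded summand of odd dimension, and only modules with infinite monodromy groups are repeated. For $p=3$ and $n=26$ or $29$, replace $M_7'$ with a second copy of $M_7$. For $n\ge39$, add copies of $M_7$ to one of the last seven rows. Lemmas~\ref{compose} and~\ref{recog} now give the required components for all the listed orthogonal groups.

For the sums in the lower part of Table~\ref{sums}, the above pairings and (\ref{fsum}) show that $f>0$. For the single module $M_{21}$ we have $f=231-121-77-33+2=2$. Adding copies of $M_7$ does not decrease $f$. Lemma~\ref{ascend} therefore deals with all the listed linear and unitary groups, except when $p=3$ and $n=26$ or $29$.

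In these two cases, $y$ acts on our composite with two blocks $J_1$, all others being $J_3$. For large $q$, choose an absolutely irreducible $\mathbb F_q$-point on its component. This lies in an orthogonal subgroup of $SL_n(q)$, and also of $SU_n(q)$. In either group, apply Lemma~\ref{jump} with $P$ a $\sigma$-stable root subgroup of the group $SL_2$ acting on the two blocks $J_1$. The new generic module is irreducible and seeded. It is not orthogonal, since $y$ has exactly one block $J_2$. It is not symplectic, since it specialises to an irreducible orthogonal module. So its component is full by Lemma~\ref{recog}.

\section{The remaining values of $n$}\label{nec}

For each unlisted $n$ we now find infinitely many $q$ for which the simple group is not a Hurwitz group. The method, applying (\ref{scott}) to $V$ and related modules, is that of~\cite{DTZ,VZ}, where many of the cases with $n<32$ can be found. The groups $L_2(q)$, $PSp_4(q)$, $Sp_6(2^e)$ and $\Omega_7(q)$ are covered by the classification in~\cite{Mac,PT}, so we omit them.

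We always choose $q$ so that the corresponding quasisimple matrix group has centre of order at most $2$. A Hurwitz generating triple then lifts to make its natural module $V$ an irreducible module of sign $\pm1$. The eigenvalues of each element are permuted by $\lambda\mapsto\lambda^r$, where $r=-q$ for unitary groups and $r=q$ otherwise. For symplectic and orthogonal groups they are also permuted by inversion.

Suppose that this forces the Brauer character values $\beta,\gamma$ of $y,z$ to be integers. Then $\beta\equiv n$ mod~$(3)$ and $\gamma\equiv n$ mod~$(7)$. For odd $p$ and sign $1$ we have
\begin{equation}\label{sym}
84\,h(S^2V)\le n(n-20)-28\beta(\beta+1)-36\gamma(\gamma+1).
\end{equation}
For odd $p$ and sign $-1$ with $\alpha=0$, we have
\begin{equation}\label{alt}
84\,h(\Lambda^2V)\le n(n-22)-28\beta(\beta-1)-36\gamma(\gamma-1).
\end{equation}
This also holds for $p=2$ and $n$ even, since $\dim(\Lambda^2V)^x$ is least when $x$ acts freely, and is then $n^2/4$. In this case $h(V)\ge0$ also gives
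\begin{equation}\label{lin}
n\ge28\beta+36\gamma.
\end{equation}
By (\ref{scott}), the left-hand sides of (\ref{sym}) and (\ref{alt}) are at least $-168$. They are non-negative if $V$ is not self-dual.

\subsection{Linear and unitary groups}

First take $q>7$ to be a prime such that $r\equiv3$ mod~$(7)$, while $r\equiv-1$ modulo $4$ and modulo every odd prime other than $7$ dividing $3n$. There are infinitely many such primes by Dirichlet's theorem. The centre has order at most $2$, both $\beta$ and $\gamma$ are integers, and $\alpha=0$ if the sign is $-1$, in which case $n$ is even.

For $n\le19$, the right-hand sides of (\ref{sym}) and (\ref{alt}) are negative. For $n=23,24,25,31$, the term $36\gamma(\gamma+1)$ is at least $216,432,216,432$, which exceeds $n(n-20)$. For $n=24$ we also have $36\gamma(\gamma-1)\ge216>48$. These dimensions are therefore excluded for both families.

For the other unitary groups, take $q=2^e$ with $e$ a large power of $2$. Then $q+1$ is coprime to $n$, and $-q$ is a primitive root modulo $3$ and $7$. For $n=20,26,32$, the right-hand side of (\ref{alt}) is negative. For $n=22,30,38$ it is non-negative only if
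\[(\beta,\gamma)=(1,1);\qquad(0,2)\hbox{ or }(3,2);\qquad(-1,3)\hbox{ or }(2,3),\]
respectively. Each of these violates (\ref{lin}).

For $L_{20}(q)$ and $L_{22}(q)$, take $q=2^e$ with $e$ a large prime. The centre is trivial, and $\beta$ is an integer. The eigenvalues $\zeta,\zeta^2,\zeta^4$ of $z$ have a common multiplicity $m_1$, and their inverses have multiplicity $m_2$. Applying (\ref{scott}) to $V\otimes W$ and $V\otimes W^*$ gives $m_i\le n/6$, so $m_i\le3$. If $m_1=m_2=3$ then $\gamma$ is an integer, and the preceding paragraph applies. Otherwise $\gamma=u+v\sqrt{-7}$ with $u\ge5/2$ and $7|v|\le u+1$. Now (\ref{alt}) holds with $\gamma(\gamma-1)$ replaced by its real part $u^2-u-7v^2$. This is positive, so again we have a contradiction.

\subsection{Symplectic and orthogonal groups}

Take $q=2^e$ with $e$ not divisible by $3$, so that $\beta$ and $\gamma$ are integers. Then (\ref{alt}) gives
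\[(n-11)^2+47\ge28\beta(\beta-1)+36\gamma(\gamma-1).\]
There is no solution for $n=10,12$ or $18$. For $n=16$ and $24$ the only solutions are $(\beta,\gamma)=(1,2)$ and $(0,3)$, which violate (\ref{lin}). This excludes these five dimensions for the symplectic groups and both types of orthogonal group.

For $n=8$ the two inequalities force $(\beta,\gamma)=(-1,1)$, so $h(S^2V^*)\le36-20-12-6=-2$. The dual of $S^2V^*$ embeds in $V\otimes V$, so its invariants have dimension at most $1$. By (\ref{scott}) there is a non-zero invariant quadratic form, which excludes $Sp_8(q)$.

Next consider orthogonal groups with $q=3^e$, where $e$ is not divisible by $3$. Then $\gamma$ is an integer. Since $y$ has an even number of blocks $J_2$, its Jordan form is a degeneration of $J_3^jJ_1^\beta$, where $n=3j+\beta$ and $0\le\beta\le2$. So (\ref{sym}) holds with this $\beta$, and for sign $1$ we need
\[(n-10)^2+68\ge28\beta(\beta+1)+36\gamma(\gamma+1).\]
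This fails for $n=8,9,11,14,17$ and $23$. For $n=8$ or $14$ and sign $-1$, (\ref{alt}) gives $h(\Lambda^2V)<0$. This is impossible, since $V$ has no non-zero invariant alternating form.

Finally, in $\Omega_{13}(7^e)$ the Jordan form of $z$ is a degeneration of $J_7J_5J_1$. Hence $h(S^2V)\le91-49-31-15=-4$, contradicting (\ref{scott}). This completes the proof of Theorem~\ref{main}.\qed

\section{Doubly Hurwitz Beauville groups}\label{beau}

To prove Corollary~\ref{dhb}, we follow the idea in~\cite{JP} of attaching two different pieces of equal size to a common part. Let $n\ge68$, and take the sum of dimension $n-36$ used in \S\ref{odd}. It has $f>0$ and contains $M_7$ or $M_{15}$, and by inspection it has $\alpha\le1$. Form two composites by adjoining either
\[M_{12}+M_{12}+M_{12}\qquad\hbox{or}\qquad M_{15}+M_7+M_7+M_7.\]
Each new summand has total pairing at least $2$ with the old ones, so both graphs are connected, and both composites have $f>0$. As in \S\ref{odd}, for large $q$ they give two Hurwitz generating triples for each of the linear, unitary and orthogonal simple groups of dimension $n$.

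The entries $(\alpha,\beta,\gamma)$ for these triples are obtained from those of the common part by adding $(0,0,-6)$ and $(-4,3,1)$. When $p=7$, the last coordinates are to be read as three extra blocks $J_5$ and one extra block $J_1$, apart from blocks $J_7$. Thus corresponding unipotent generators have different Jordan forms. Corresponding semisimple generators have integer Brauer character values of different absolute values: for $x$ this is because the common part has $\alpha\ne2$, and for $y$ and $z$ it is because the differences are odd.

It follows that no generator in one triple is conjugate to a power of a generator in the other, even in $PGL_n(k)$. This proves Corollary~\ref{dhb}.\qed

\end{document}
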